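\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\setenumerate{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{propA}{Proposition A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}

\title{Stable automorphisms of the little disks operads}
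\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the higher homotopy groups of the space of automorphisms of the $k$-truncated little $n$-disks $\infty$-operad, for every $k$ and for $n$ large. They contain the stable homotopy groups of spheres as a summand, and are equal to them when $k$ is not a prime power. It follows that the truncated operads of a vector bundle stably depend only on its spherical fibration. It also follows that, for $M$ a closed smooth manifold and $N$ large, the configuration space of $k$ points in $M\times\R^N$ depends only on the homotopy type of $M$.
\end{abstract}

\tableofcontents

\section{Introduction}

Dendroidal sets \cite{MW07} and simplicial operads are equivalent models for \emph{$\infty$-operads} \cite{CM13}. One passes from the first to the second by the rigidification functor $W_!$, which Bonventre and Pereira \cite{BP20}, following Dugger and Spivak \cite{DS11}, described in terms of necklaces. Such a description presents an $\infty$-operad by cells, so that building maps out of it becomes a problem in obstruction theory. For reduced $\infty$-operads, sorting the cells by arity gives the dendroidal tower of G\"oppl and Weiss \cite{GW},
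\begin{equation}\label{TOWER}
\Map(P,Q)\to\cdots\to\Map_{\le k}(P,Q)\to\Map_{\le k-1}(P,Q)\to\cdots\to\Map_{\le1}(P,Q)\simeq *,
\end{equation}
whose $k$-th stage is the space of maps between the truncations to arities at most $k$.

The basic test case for this theory is the little $n$-disks operad $E_n$. Its space of automorphisms $\Aut(E_n)$, and the spaces $\Aut_{\le k}(E_n)$ of automorphisms of its truncations, are the structure groups of embedding calculus \cite{BW18,KK24}. They sit between the homeomorphisms of $\R^n$ and the self-equivalences of $S^{n-1}\simeq E_n(2)$:
\begin{equation}\label{SANDWICH}
\Top(n)\to\Aut(E_n)\to\Aut_{\le k}(E_n)\to G(n).
\end{equation}

We recall what is known about these spaces. Horel \cite{Hor17} showed that $\Aut(E_2)\simeq O(2)$. Fresse, Turchin and Willwacher \cite{FTW} computed the mapping spaces between the rationalized operads in terms of graph complexes. Boavida de Brito and Weiss \cite{BW18,BW24} identified $\Map(E_m,E_n)$ with a topological Stiefel manifold when $n-m\ge3$. In codimension zero this would say that the first map in \eqref{SANDWICH} is an equivalence, but Krannich and Kupers \cite{KK24} showed that in general it is not. Krannich, Kupers and Mezher \cite{KKM} determined, in dimensions $\not\equiv1\pmod 4$, which exotic spheres are detected by truncated diagrams of framed configuration spaces. We know of no integral computation of $\pi_*\Aut_{\le k}(E_n)$ for $k,n\ge3$. One difficulty is that, in codimension zero, the layers of \eqref{TOWER} do not become more connected as $k$ grows.

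The goal of this paper is to carry out this computation for all $k$, when $n$ is large. The answer lies at the right end of \eqref{SANDWICH} rather than at the left.

\subsection{Main results}

Our method is to treat the codimension as the variable of Weiss' orthogonal calculus \cite{Wei95}. For an inner product space $V$, let
\[
A_m(V)=\Top(\R^m\oplus V)/\Top(\R^m\oplus V,\R^m)
\]
be the topological Stiefel manifold, so that $A_m(0)=\Top(m)$. Write $T_\infty$ for the limit of the Taylor tower. Our first result says what replaces the theorem of Boavida de Brito and Weiss in low codimension.

\begin{propA}
For $m\ge3$ and every $V$ there is an equivalence $\Map(E_m,E_{\R^m\oplus V})\simeq T_\infty A_m(V)$ under $A_m(V)$. In particular, $\Top(m)\to\Map(E_m,E_m)$ is the Taylor approximation $A_m(0)\to T_\infty A_m(0)$.
\end{propA}

Let $G=\colim_nG(n)$, so that $\pi_iG$ is the stable stem $\pi_i^s$ for $i\ge1$. Let $e\colon\Aut_{\le k}(E_n)\to G$ be induced by \eqref{SANDWICH}. Write $\partial_k$ for the $k$-th Goodwillie derivative of the identity functor of pointed spaces, and set
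\[
\D_k(X)=(\partial_k\wedge X^{\wedge k})_{h\Sigma_k}
\]
for a spectrum $X$. The following is our main result.

\begin{thmB}
Let $k\ge2$, $i\ge1$ and $n\ge(k^2+1)(i+2k)$. Then $e_*\colon\pi_i\Aut_{\le k}(E_n)\to\pi_i^s$ is split surjective, and
\[
\pi_i\Aut_{\le k}(E_n)\;\cong\;\pi_i^s\oplus\pi_{i-2}\D_k(S^{-1}),
\]
the second summand being the kernel of $e_*$ (for $i=1$, the kernel is only identified as a pointed set). Moreover:
\begin{enumerate}
\item if $k$ is not a prime power, then $e_*$ is an isomorphism;
\item if $k$ is a power of the prime $p$, then the kernel of $e_*$ is a finite $p$-group;
\item if $k\ge3$, then restriction to arities at most $k-1$ annihilates the kernel of $e_*$.
\end{enumerate}
\end{thmB}

For $k=2$ this amounts to the Kahn--Priddy theorem, cf.\ Example \ref{KP EX}. The theorem has two geometric consequences. An $\R^n$-bundle $\xi$ determines, through \eqref{SANDWICH}, a bundle of operads $E_\xi$.

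\begin{corC}
Let $K$ be a finite complex, let $k\ge2$, and let $n$ be sufficiently large in terms of $k$ and $\dim K$.
\begin{enumerate}
\item Every oriented $S^{n-1}$-fibration over $K$ is the fibration of binary operations of a bundle of $k$-truncated $E_n$-operads.
\item If two oriented $\R^n$-bundles $\xi,\eta$ over $K$ have equivalent oriented spherical fibrations, then the $k$-truncations of $E_\xi$ and $E_\eta$ are equivalent over $K$.
\end{enumerate}
\end{corC}

\begin{corD}
Let $M$ and $M'$ be homotopy equivalent closed smooth manifolds and let $k\ge 2$. For $N$ sufficiently large in terms of $k$ and $\dim M$, there is a $\Sigma_k$-equivariant homotopy equivalence
\[
\Conf_k(M\times\R^N)\simeq\Conf_k(M'\times\R^N).
\]
\end{corD}

Without the factor $\R^N$ this is false \cite{LS05}. Aouina and Klein \cite{AK04} proved that a high suspension of $\Conf_k(M)$ is a homotopy invariant, whereas Corollary D concerns the unstable homotopy type. For tangential homotopy equivalences it is immediate from Mazur's theorem \cite{Maz61}. The point is that $M$ and $M'$ may have different Pontryagin classes.

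\begin{remark}
Theorem B leaves two questions open. It does not determine $\pi_0\Aut_{\le k}(E_n)$. Also, its range depends on $k$, so it does not compute $\colim_n\Aut(E_n)$. We have not tried to optimize the range.
\end{remark}

We now outline the proof, which compares three functors of $V$:
\[
\Map_{\le k}(E_m,E_{\R^m\oplus V})\longleftarrow A_m(V)\longrightarrow G/G(V).
\]
At $V=0$ the right map is $\Top(m)\to G$, which is far from an equivalence. However, for $\dim V\ge3$ it is highly connected, and the left map is the $k$-th approximation to an equivalence. In \S\ref{TAYLOR SEC} we show that the left functor is close to being polynomial of degree $k-1$, even at $V=0$. Since a polynomial functor is determined by its values in high dimensions, this identifies it with $T_{k-1}(G/G(-))$ in a range, cf.\ Theorem \ref{COMPARE THM}. In \S\ref{ORIGIN SEC} we evaluate the latter at $V=0$. To do so we interleave the Taylor tower of $G(V)$ with a tower of spaces of sections over the unit sphere of $V$. These are contractible when $V=0$, because that sphere is then empty. The corollaries are deduced in \S\ref{APP SEC}.

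Combining embedding calculus with orthogonal calculus is an idea we take from \cite{ALV07}. The use of Goodwillie's tower to study orthogonal functors such as $\Omega^VS^V$ goes back to \cite{Aro98}.

\section{Preliminaries}

All limits, colimits, fibres and quotients are derived. A map is \emph{$r$-connected} if its fibres are $(r-1)$-connected. It is an \emph{$r$-equivalence} if it is bijective on $\pi_i$ for all $i\le r$ and all base points. An $(r+1)$-connected map is an $r$-equivalence, and $r$-equivalences satisfy two out of three.

Throughout, $V$ is a finite dimensional real inner product space and $c=\dim V$. We write $S(V)$, $D(V)$ and $S^V$ for its unit sphere, unit disk and one-point compactification.

\subsection{The arity tower}

An $\infty$-operad $Q$ is \emph{reduced} if it has one color and $Q(0)\simeq Q(1)\simeq*$. Inserting the nullary operation makes $S\mapsto Q(S)$ a contravariant functor on finite sets and injections, and we set
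\[
\Mat_jQ=\lim_{S\subsetneq\{1,\dots,j\}}Q(S).
\]
Viewing $Q$ as a dendroidal Segal space, its $k$-truncation is its restriction to closed trees whose vertices have at most $k$ inputs. Limits of reduced $\infty$-operads are computed in each arity, and $\Map_{\le k}(P,-)$ preserves them.

Let $FM_m(j)$ be the space of $j$-ary operations of the Fulton--MacPherson model of $E_m$. For $j\ge2$ it is a compact manifold with corners of dimension $m(j-1)-1$, with a free $\Sigma_j$-action.

\begin{theorem}[\cite{GW}]\label{GW THM}
Let $Q$ be reduced. Then $\Map(E_m,Q)$ is the limit of the tower \eqref{TOWER}. The fibre of $\Map_{\le j}(E_m,Q)\to\Map_{\le j-1}(E_m,Q)$ over a point $f$ is, naturally in $Q$, the space of $\Sigma_j$-equivariant diagonal fillers of a square determined by $f$,
\[
\begin{array}{ccc}
\partial FM_m(j)&\longrightarrow&Q(j)\\
\downarrow&&\downarrow\\
FM_m(j)&\longrightarrow&\Mat_jQ.
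\end{array}
\]
For $Q=E_n$, the right vertical map is $((j-1)(n-2)+1)$-connected.
\end{theorem}

\begin{definition}
We set $\M_m(V)=\Map(E_m,E_{\R^m\oplus V})$ and $\M_{m,k}(V)=\Map_{\le k}(E_m,E_{\R^m\oplus V})$.
\end{definition}

Note that $\Aut_{\le k}(E_m)$ is a union of components of $\M_{m,k}(0)$.

\subsection{Stiefel manifolds}\label{STIEFEL SEC}

Let $G(V)$ be the monoid of self-equivalences of $S(V)$. It is a functor of $V$ via the join. Explicitly, consider the associative operation
\begin{equation}\label{MU}
\mu\colon D(V)\times D(U)\to D(V\oplus U),\qquad \mu(x,u)=\sqrt{1-|u|^2}\;x+u.
\end{equation}
Then $g\in G(V)$ is sent to the map $\mu(x,u)\mapsto\mu(g(x),u)$, where $x\in S(V)$. Writing $W=\R^m\oplus V$, we set
\[
B_m(V)=G(W)/G(V),\qquad B(V)=\colim_mB_m(V)=G(\R^\infty\oplus V)/G(V).
\]

In the definition of $A_m(V)$, the group $\Top(W)$ consists of the homeomorphisms fixing the origin, and $\Top(W,\R^m)$ of those fixing $\R^m$ pointwise. There are natural transformations
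\[
\M_m\xleftarrow{\ \alpha\ }A_m\xrightarrow{\ \beta\ }B_m.
\]

To define $\alpha$, recall from \cite{BW18} that $W\mapsto E_W$ extends to an $\infty$-functor on Euclidean spaces and injective continuous maps, with $E_W(S)$ naturally equivalent to $\Conf_S(W)$. One applies this functor to the restriction of a homeomorphism to $\R^m$.

To define $\beta$, let $\mathcal G(W)$ be the monoid of maps $f\colon W\to W$ with $f^{-1}(0)=0$ which are self-equivalences of $W\setminus0$. Let $\mathcal G(W,\R^m)$ consist of those $f$ which fix $\R^m$ pointwise and restrict to a self-equivalence of $W\setminus\R^m$. Both are functors of $V$ via $f\mapsto f\times\mathrm{id}$. Coning gives natural maps $G(W)\to\mathcal G(W)$ and $G(V)\to\mathcal G(W,\R^m)$. These are equivalences, since the radial component of $f$, and in the second case also its $\R^m$-component, range over convex sets. The inclusion $\Top(W)\subset\mathcal G(W)$ then induces $\beta$.

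We use the following two results from geometric topology.

\begin{theorem}\label{INPUT THM}
Let $m\ge3$ and $c\ge3$.
\begin{enumerate}
\item \cite{BW24} The map $\alpha\colon A_m(V)\to\M_m(V)$ is an equivalence.
\item \cite{Las76,RS70} The map $\beta\colon A_m(V)\to B_m(V)$ is $m$-connected.
\end{enumerate}
\end{theorem}

In (i) we have identified $A_m(V)$ with the space of locally flat embeddings $\R^m\to W$, as in \cite{Las76}. Since $G(n)\to G$ is $(n-1)$-connected, (ii) implies that $A_m(V)\to B(V)$ is also $m$-connected.

Write $QS^V=\Omega^\infty\Sigma^\infty S^V$. There are natural maps from $\M_{m,k}(V)$, for $k\ge2$, and from $B_m(V)$ to
\[
\Map(\R^m\setminus0,\,W\setminus0)\simeq\Map(S^{m-1},S(W)).
\]
The first evaluates in arity two, and the second restricts a map to $\R^m$. They agree on $A_m(V)$, as one sees on configurations of the form $(0,x)$. Suspending and stabilizing, we obtain natural maps
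\begin{equation}\label{EMAPS}
e\colon\M_{m,k}(V)\to QS^V,\qquad e\colon B(V)\to QS^V
\end{equation}
which agree on $A_m(V)$. For $V=0$ the second is the inclusion $G\subset QS^0$ of the components of degree $\pm1$, and the first extends the map $e$ of Theorem B.

\subsection{Functor calculus}

An \emph{orthogonal functor} is a continuous functor from inner product spaces and linear isometric embeddings to spaces. Following \cite{Wei95}, set
\[
\tau_dF(V)=\lim_{0\ne U\subseteq\R^{d+1}}F(V\oplus U),\qquad T_dF=\colim_N\tau_d^NF,
\]
where the limit is over the topological poset of nonzero subspaces. One calls $F$ \emph{$d$-polynomial} if $F\to\tau_dF$ is an equivalence. We recall the following facts.

A $(d-1)$-polynomial functor is $d$-polynomial, and $F\to T_dF$ is the universal map to a $d$-polynomial functor. The functor $T_d$ preserves finite limits, and $T_\infty F=\lim_dT_dF$. Lastly, if $\Theta$ is a spectrum with an action of a finite group $H$, and $\rho$ is a $d$-dimensional orthogonal representation of $H$, then
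\begin{equation}\label{HOMOG}
V\mapsto\Omega^\infty(\Theta\wedge S^{\rho\otimes V})_{hH}
\end{equation}
is $d$-polynomial. This follows from \cite[Example 5.7]{Wei95} by inducing $\Theta$ along $H\to O(d)$.

\begin{lemma}[{cf.\ the erratum to \cite{Wei95}}]\label{WEISS LEM}
Let $p$ be a map of orthogonal functors.
\begin{enumerate}
\item If $p(V)$ is $((d+1)c+b)$-connected for all $c\ge c_0$, then $\tau_d^Np(V)$ is $((d+1)c+b+N)$-connected for all $c\ge c_0-N$. In particular, $T_dp$ is an equivalence.
\item If $p(V)$ is $r$-connected for all $c\ge c_0$, then $\tau_d^Np(V)$ is $(r-N(d+1)^2)$-connected for all $c\ge c_0-N$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $N=1$. In the classifying space of the poset of nonzero subspaces, the part spanned by chains with largest member of dimension $u$ has dimension
\[
u(d+1-u)+\tfrac12u(u+1)-1\le(d+1)u-1<(d+1)^2.
\]
Over this part the limit takes values in spaces of the form $F(V\oplus U)$ with $\dim U=u\ge1$. Both claims follow by obstruction theory.
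\end{proof}

We also need the Goodwillie tower $P_j$ of the identity functor $I$ of pointed spaces \cite{Goo03}. One has $P_0=*$, and there are natural fibre sequences
\begin{equation}\label{GOOD}
P_j(X)\to P_{j-1}(X)\to\Omega^\infty\Sigma\D_j(\Sigma^\infty X).
\end{equation}
The spectrum $\partial_j$ is finite. If $X$ is $r$-connected with $r\ge1$, then $X\to P_j(X)$ is $((j+1)r+1)$-connected.

\begin{lemma}\label{AM LEM}
Let $k\ge2$. The spectrum $\D_k(S^{-1})$ is contractible if $k$ is not a prime power. If $k$ is a power of $p$, its homotopy groups are finite $p$-groups.
\end{lemma}

\begin{proof}
Arone and Mahowald \cite{AM99} show that $\D_k(S^1)$ is rationally trivial, and has trivial mod $\ell$ homology unless $k$ is a power of the prime $\ell$. Twice the permutation representation of $\Sigma_k$ is orientable, so the Thom isomorphism gives $H_*\D_k(S^{-1})\cong H_{*+2k}\D_k(S^1)$. As $\D_k(S^{-1})$ is bounded below and of finite type, the claim follows.
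\end{proof}

\section{The arity tower as a Taylor tower}\label{TAYLOR SEC}

In this section $m\ge3$ and $k\ge2$. We first show that $\M_{m,k}$ is well approximated by its Taylor tower at every $V$, including $V=0$.

\begin{lemma}\label{REL LEM}
Let $Q\to Q'$ be a map of reduced $\infty$-operads which is $N$-connected in arities at most $k$. Then $\Map_{\le k}(E_m,Q)\to\Map_{\le k}(E_m,Q')$ is $(N-k-m(k-1)+1)$-connected.
\end{lemma}

\begin{proof}
Let $2\le j\le k$. The poset of proper subsets of $\{1,\dots,j\}$ has dimension $j-1$, so $\Mat_jQ\to\Mat_jQ'$ is $(N-j+1)$-connected. Hence
\[
Q(j)\to Q'(j)\times_{\Mat_jQ'}\Mat_jQ
\]
is $(N-j)$-connected. By Theorem \ref{GW THM}, the fibres of the induced map between the $j$-th layers of the two towers are spaces of equivariant lifts of $\partial FM_m(j)\subset FM_m(j)$ against this map. Since the action is free and $\dim FM_m(j)=m(j-1)-1$, the map of layers is $(N-j-m(j-1)+1)$-connected. This number decreases with $j$, so the claim follows by induction up the tower.
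\end{proof}

\begin{lemma}\label{CONF LEM}
Let $C_j(V)=\Conf_j(\R^m\oplus V)$. For all $j$, $d$ and $V$, the map $C_j(V)\to\tau_dC_j(V)$ is $N$-connected, where $N=(d+1)(m+c-2)+1$.
\end{lemma}

\begin{proof}
Choose base configurations on the first axis of $\R^m$. The Fadell--Neuwirth fibrations then give fibre sequences of orthogonal functors
\[
Y\to C_j\to C_{j-1},\qquad Y(V)\simeq S^V\wedge\bigvee\nolimits_{j-1}S^{m-1}.
\]
The space $Y(V)$ is $(m+c-2)$-connected, so $Y(V)\to P_dY(V)$ is $N$-connected. By \eqref{GOOD}, \eqref{HOMOG} and induction, $V\mapsto P_dY(V)$ is $d$-polynomial. Lemma \ref{WEISS LEM}(i) therefore shows that $\tau_dY\to\tau_dP_dY\simeq P_dY$ is $(N+1)$-connected. It follows that $Y\to\tau_dY$ is $N$-connected.

Now induct on $j$. The functor $\tau_d$ preserves fibre sequences. The space $C_{j-1}(V)$ is connected, and by the induction hypothesis so is $\tau_dC_{j-1}(V)$. Thus the estimates for the base and the fibre give the estimate for $C_j$.
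\end{proof}

\begin{proposition}\label{EST PROP}
\begin{enumerate}
\item For $c\ge3$, the map $\M_m(V)\to\M_{m,k}(V)$ is $(kc-2k+1)$-connected.
\item For all $V$ and $d$, every map in the sequence $\M_{m,k}(V)\to\tau_d\M_{m,k}(V)\to\tau_d^2\M_{m,k}(V)\to\cdots$ is $((d+1)c+b)$-connected, where
\[
b=(d+1)(m-2)-m(k-1)-k+2.
\]
For $d=k-1$, one has $b=m-3k+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{GW THM}, the connectivity of $\M_{m,j}(V)\to\M_{m,j-1}(V)$ is at least
\[
(j-1)(m+c-2)+1-\bigl(m(j-1)-1\bigr)=(j-1)(c-2)+2.
\]
Taking all $j>k$ gives (i).

For (ii), note that $\tau_d\M_{m,k}(V)=\Map_{\le k}(E_m,Q')$, where $Q'=\lim_UE_{\R^m\oplus V\oplus U}$ has $Q'(j)\simeq\tau_dC_j(V)$. Lemmas \ref{REL LEM} and \ref{CONF LEM} give the estimate for the first map, and Lemma \ref{WEISS LEM}(i) gives it for the others.
\end{proof}

\begin{proof}[Proof of Proposition A]
Consider the maps $\M_m\to T_\infty\M_m\leftarrow T_\infty A_m$. The right one is an equivalence by Theorem \ref{INPUT THM}(i) and Lemma \ref{WEISS LEM}(i).

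By Proposition \ref{EST PROP}(i), the map $T_d\M_m\to T_d\M_{m,k}$ is an equivalence for $k>d$. Exchanging limits gives $T_\infty\M_m\simeq\lim_kT_\infty\M_{m,k}$. As $m\ge3$, the number $b$ in Proposition \ref{EST PROP}(ii) tends to infinity with $d$, so $\M_{m,k}\simeq T_\infty\M_{m,k}$. Since $\M_m\simeq\lim_k\M_{m,k}$, the left map is an equivalence too.
\end{proof}

In particular, $A_m\to\M_{m,k}$ becomes an equivalence after applying $T_{k-1}$. We may thus define
\[
\theta\colon\M_{m,k}\longrightarrow T_{k-1}\M_{m,k}\xleftarrow{\ \simeq\ }T_{k-1}A_m\longrightarrow T_{k-1}B.
\]
These maps are compatible as $k$ varies. They are also compatible with \eqref{EMAPS}: the functor $QS^V$ is $1$-polynomial, so $e$ extends to $T_{k-1}B$, and $e\theta\simeq e$.

\begin{theorem}\label{COMPARE THM}
Let $r\ge0$ and $m\ge(k^2+1)(r+2k)$. Then $\theta\colon\M_{m,k}(V)\to T_{k-1}B(V)$ is an $r$-equivalence for every $V$.
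\end{theorem}

\begin{proof}
Write $\tau=\tau_{k-1}$, $T=T_{k-1}$ and $N_0=r+2k$, so that $N_0\ge3$. We let $m$ vary for the moment, and record three facts, each valid at every $V$.
\begin{enumerate}[(a)]
\item If $m\ge r+3k$, all the maps $\M_{m,k}\to\tau\M_{m,k}\to\cdots\to T\M_{m,k}$ are $r$-equivalences. This is Proposition \ref{EST PROP}(ii).
\item If $N\ge N_0$, then $\tau^NA_m\to\tau^N\M_{m,k}$ is an $r$-equivalence. Indeed, it is $(N-2k+1)$-connected by Theorem \ref{INPUT THM}(i), Proposition \ref{EST PROP}(i) and Lemma \ref{WEISS LEM}(i).
\item If $N\ge3$ and $m\ge Nk^2+r+1$, then $\tau^NA_m\to\tau^NB$ is an $r$-equivalence. This follows from Theorem \ref{INPUT THM}(ii) and Lemma \ref{WEISS LEM}(ii).
\end{enumerate}
By (a) and (b), the map $\tau^NA_m\to\tau^{N+1}A_m$ is an $r$-equivalence for all $N\ge N_0$ and all $m\ge r+3k$. Given $N\ge N_0$, choose $m$ so large that (c) applies to both $N$ and $N+1$. This shows that $\tau^NB\to\tau^{N+1}B$ is an $r$-equivalence, a statement in which $m$ no longer appears. Hence $\tau^{N_0}B\to TB$ is an $r$-equivalence.

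Now let $m$ be as in the theorem. Then $\tau^{N_0}A_m\to TA_m$ is an $r$-equivalence, and (c) applies to $N_0$. Thus $TA_m\to TB$ is an $r$-equivalence. By (a), so is $\theta$.
\end{proof}

\section{The Taylor tower of $G(V)$ at the origin}\label{ORIGIN SEC}

We model reduced homotopy functors from finite pointed complexes to pointed spaces by continuous functors $H$ with $H(*)=*$.

\begin{definition}\label{GAMMA DEF}
For such an $H$, let $\Gamma H(V)$ be the pointed space of sections of the bundle over $S(V)$ whose fibre at $x$ is $H(S(V),x)$.

This is an orthogonal functor. For $u\in D(U)$, the operation \eqref{MU} gives a pointed map
\[
\mu_u=\mu(-,u)\colon(S(V),x)\to(S(V\oplus U),\mu(x,u)),
\]
and we send a section $\sigma$ to the section
\begin{equation}\label{STRUCT}
\mu(x,u)\mapsto H(\mu_u)\,\sigma(x).
\end{equation}
When $|u|=1$ the map $\mu_u$ is constant, and the value in \eqref{STRUCT} is understood to be the base point. Thus \eqref{STRUCT} is well defined and continuous. Functoriality follows from the associativity of $\mu$.
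\end{definition}

The construction $\Gamma$ preserves equivalences and fibre sequences. For the identity functor, $\Gamma I(V)$ is the space of all self-maps of $S(V)$, based at the identity and made functorial by the join. Since $S(0)$ is empty,
\begin{equation}\label{EMPTY}
\Gamma H(0)=*\qquad\text{for every }H.
\end{equation}

Let $\rho$ be the permutation representation of $\Sigma_j$, and $\bar\rho$ its reduced summand, of dimension $j-1$.

\begin{lemma}\label{LAYER LEM}
Let $\Theta$ be a spectrum with $\Sigma_j$-action. Set $H(X)=\Omega^\infty(\Theta\wedge X^{\wedge j})_{h\Sigma_j}$ and $\Theta'=\Theta\wedge(S^{-1})^{\wedge j}$. Then there is a fibre sequence of orthogonal functors
\[
\Gamma H(V)\to\Omega^\infty\Sigma(\Theta'\wedge S^{\bar\rho\otimes V})_{h\Sigma_j}\to\Omega^\infty\Sigma(\Theta'\wedge S^{\rho\otimes V})_{h\Sigma_j}.
\]
In particular, $\Gamma H$ is $j$-polynomial.
\end{lemma}

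\begin{proof}
Put $L(Y)=(\Theta'\wedge Y^{\wedge j})_{h\Sigma_j}$, so that $H(X)\simeq\Omega^\infty L(\Sigma X)$, and put $Y_V=D(V)/S(V)$. The chords issuing from $x$ give a homeomorphism
\[
\Sigma(S(V),x)\to Y_V,\qquad(y,t)\mapsto ty+(1-t)x.
\]
It commutes with the maps $\mu_u$, since these are affine. Hence $\Gamma H(V)\simeq\Omega^\infty\Map(S(V)_+,L(Y_V))$, with structure maps given by \eqref{STRUCT} with $L$ in place of $H$.

The same formula makes sense for all $x\in D(V)$. It turns
\[
\Map(Y_V,L(Y_V))\to\Map(D(V)_+,L(Y_V))\to\Map(S(V)_+,L(Y_V))
\]
into a fibre sequence of spectrum-valued orthogonal functors. We identify its first two terms, using the homeomorphism $Y_V\cong S^V$ given by $v\mapsto v/\sqrt{1-|v|^2}$.

Evaluation at $0\in D(V)$ identifies the middle term, naturally in $V$, with $L(S^V)=(\Theta'\wedge S^{\rho\otimes V})_{h\Sigma_j}$.

For the first term, note that $\mu$ becomes the case $\lambda=1$ of the family of homeomorphisms
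\[
\mu^\lambda\colon S^V\wedge S^U\to S^{V\oplus U},\qquad\mu^\lambda(v,u)=v+\sqrt{1+\lambda|v|^2}\;u,\qquad0\le\lambda\le1.
\]
Each $\mu^\lambda$ is associative, because $1+\lambda|\mu^\lambda(v,u)|^2=(1+\lambda|v|^2)(1+\lambda|u|^2)$. We thus have a continuous family of orthogonal functor structures on $\Omega^VL(S^V)$, and these are all equivalent. For $\lambda=0$ the structure maps are the standard ones, given by the assembly map $L(S^V)\wedge S^U\to L(S^V\wedge S^U)$. Assembly is induced by the diagonal $U\subset\rho\otimes U$. Therefore the splitting $\rho\otimes V=V\oplus(\bar\rho\otimes V)$ gives a natural equivalence
\[
(\Theta'\wedge S^{\bar\rho\otimes V})_{h\Sigma_j}\xrightarrow{\ \simeq\ }\Omega^VL(S^V).
\]

Rotating the fibre sequence and applying $\Omega^\infty$ proves the first claim. The second follows from \eqref{HOMOG}.
\end{proof}

\begin{proposition}\label{ORIGIN PROP}
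For $k\ge2$ there is a pointed equivalence
\[
T_{k-1}G(0)\simeq\Omega^\infty\Sigma\D_k(S^{-1}),
\]
and the map $T_{k-1}G(0)\to T_{k-2}G(0)$ is null.
\end{proposition}

\begin{proof}
We first prove both claims with $\Gamma I$ in place of $G$. By \eqref{GOOD}, Lemma \ref{LAYER LEM} and induction, $\Gamma P_j$ is $j$-polynomial. For $c\ge3$, the connectivity of $\Gamma I(V)\to\Gamma P_j(V)$ is at least
\[
(j+1)(c-2)+1-(c-1)=jc-2j.
\]
Thus $T_{j-1}\Gamma I\simeq T_{j-1}\Gamma P_j$, by Lemma \ref{WEISS LEM}(i). The maps in the Taylor tower of $\Gamma I$ therefore factor as
\begin{equation}\label{INTERLEAVE}
T_j\Gamma I\to T_j\Gamma P_j\simeq\Gamma P_j\to T_{j-1}\Gamma P_j\simeq T_{j-1}\Gamma I.
\end{equation}
By \eqref{EMPTY}, they are null at $V=0$.

Next, let $H$ be the fibre of $P_k\to P_{k-1}$, so that $H(X)=\Omega^\infty(\partial_k\wedge X^{\wedge k})_{h\Sigma_k}$. Applying $T_{k-1}\Gamma$ gives a fibre sequence
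\[
T_{k-1}\Gamma H\to T_{k-1}\Gamma I\to\Gamma P_{k-1}.
\]
Its base is contractible at $V=0$, so $T_{k-1}\Gamma I(0)\simeq T_{k-1}\Gamma H(0)$. Now apply Lemma \ref{LAYER LEM} with $\Theta=\partial_k$. The middle term there is $(k-1)$-polynomial. The last term has connectivity $kc$ up to an additive constant, so $T_{k-1}$ sends it to a point. Hence
\[
T_{k-1}\Gamma H(0)\simeq\Omega^\infty\Sigma\bigl(\partial_k\wedge(S^{-1})^{\wedge k}\bigr)_{h\Sigma_k}=\Omega^\infty\Sigma\D_k(S^{-1}).
\]

Lastly, $G(V)$ is the preimage of $\{\pm1\}$ under the degree map from $\Gamma I(V)$ to the constant functor $\Z$. So $T_{k-1}G(0)$ is the preimage of $\{\pm1\}$ in $T_{k-1}\Gamma I(0)$. The degree factors through $T_0\Gamma I$, so by \eqref{INTERLEAVE} it is constant, equal to $1$, on $T_{k-1}\Gamma I(0)$. Thus $T_{k-1}G(0)=T_{k-1}\Gamma I(0)$. The map to $T_{k-2}G(0)$ is null, since $T_{k-2}G(0)$ is a union of components of $T_{k-2}\Gamma I(0)$.
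\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{COMPARE THM} with $m=n$, $r=i$ and $V=0$, we may replace $\Aut_{\le k}(E_n)$ by $T_{k-1}B(0)$, compatibly with $e$ and with restriction in $k$.

In the fibre sequence $G(V)\to G(\R^\infty\oplus V)\to B(V)$, the middle functor is equivalent to the constant functor $G$. Applying $T_{k-1}$ and evaluating at $0$ gives a fibre sequence
\[
T_{k-1}G(0)\to G\to T_{k-1}B(0).
\]
The composite of the second map with $e\colon T_{k-1}B(0)\to QS^0$ is the inclusion $G\subset QS^0$. This inclusion is injective on $\pi_0$ and bijective on higher homotopy groups. Hence $e_*$ is split surjective, and the boundary map restricts to a bijection
\[
\ker e_*\xrightarrow{\ \cong\ }\pi_{i-1}T_{k-1}G(0),
\]
which is a homomorphism for $i\ge2$. By Proposition \ref{ORIGIN PROP}, the target is $\pi_{i-2}\D_k(S^{-1})$.

Claims (i) and (ii) now follow from Lemma \ref{AM LEM}. Claim (iii) follows since the bijection is natural in $k$ and $T_{k-1}G(0)\to T_{k-2}G(0)$ is null.
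\end{proof}

\section{Bundles of operads and configuration spaces}\label{APP SEC}

\begin{proof}[Proof of Corollary C]
Both claims pass from $k$ to any smaller integer, so we may assume that $k$ is not a prime power. Let $\Aut^0_{\le k}(E_n)$ and $SG(n)$ denote the identity components. Evaluation in arity two is a map of monoids, so it induces a map
\[
B\Aut^0_{\le k}(E_n)\to BSG(n).
\]
For large $n$, Theorem B(i) shows that this is an isomorphism on homotopy groups in degrees at most $\dim K+1$. It is therefore bijective on homotopy classes of maps out of $K$. Surjectivity gives (i). Injectivity gives (ii), since the group of orientation preserving homeomorphisms of $\R^n$ is connected, and so maps to $\Aut^0_{\le k}(E_n)$.
\end{proof}

To prove Corollary D we express the configuration spaces of the total space $|\nu|$ of a vector bundle $\nu$ over $M$ in terms of those of its fibres. For a finite set $S$, let $C_S(\nu)\to M$ be the bundle with fibres $\Conf_S(\nu_x)$.

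Let $\mathcal P$ be the poset of tuples $U=(U_1,\dots,U_k)$ of open disks in $M$, any two of which are equal or disjoint, ordered by inclusion. We identify $U$ with the open subset $\prod_iU_i$ of $M^k$. These subsets form a basis. For each disk $D$ occurring in $U$, put $S_D=\{i: U_i=D\}$, and define
\[
Z_\nu(U)=\prod_D\bigl\{\text{sections of }C_{S_D}(\nu)\text{ over }D\bigr\}.
\]
Restricting sections and forgetting points makes $Z_\nu$ a $\Sigma_k$-equivariant presheaf on $\mathcal P$.

\begin{lemma}\label{GLUE LEM}
There is an equivalence $\Conf_k(|\nu|)\simeq\colim_{\mathcal P^{op}}Z_\nu$ of spaces with $\Sigma_k$-action.
\end{lemma}

\begin{proof}
We work with sheaves of spaces on the manifold $X=M^k$. Their equivalences are detected on stalks, and there is a colimit preserving functor $\Pi$ from sheaves to spaces which sends an open set to its homotopy type \cite[Appendix A]{Lur}.

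For a submersion $Y\to X$, let $s(Y)$ be the sheaf of spaces of continuous sections. Its stalk at $x$ is the homotopy type of the fibre $Y_x$. We claim that $\Pi s(Y)\simeq Y$, naturally in $Y$. Let $\mathcal Y$ be the basis of $Y$ consisting of the open sets $Y'$ on which the submersion is isomorphic to a projection $O\times\R^q\to O$, with $O\subset X$ open and contractible. The Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lur} gives $Y\simeq\colim_{\mathcal Y}*$. Applied to each fibre, it shows that $\colim_{\mathcal Y}s(Y')\to s(Y)$ is an equivalence on stalks. Since $s(Y')$ is the sheaf represented by $O$, we have $\Pi s(Y')\simeq*$, and the claim follows.

Now take the submersion $Y=\Conf_k(|\nu|)\to M^k$. A point of $Z_\nu(U)$ is a tuple of sections $\sigma_i$ of $\nu$ over $U_i$, where $\sigma_i$ and $\sigma_j$ nowhere agree if $i\ne j$ and $U_i=U_j$. It determines the section $(x_i)\mapsto(\sigma_i(x_i))$ of $Y$ over $U$. We obtain a map of sheaves
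\[
\colim_{(U,\sigma)}U\to s(Y),
\]
where the colimit is over the category of elements of $Z_\nu$. The stalk of the source at $x$ is $\colim_{U\ni x}Z_\nu(U)$. The tuples $U$ in which $U_i=U_j$ exactly when $x_i=x_j$ are cofinal in this colimit, and for them evaluation at $x$ is an equivalence $Z_\nu(U)\to Y_x$. So the map of sheaves is an equivalence. Applying $\Pi$ proves the lemma, as every construction used is equivariant.
\end{proof}

\begin{proof}[Proof of Corollary D]
Let $f\colon M\to M'$ be a homotopy equivalence. For large $N$, choose a vector bundle $\nu$ of rank $N$ over $M$ with $TM\oplus\nu\cong f^*TM'\oplus\R^N$. By Mazur's theorem \cite{Maz61}, the manifold $|\nu|$ is diffeomorphic to $M'\times\R^N$. By Atiyah's theorem \cite{Ati61}, the stable spherical fibration of the tangent bundle is a homotopy invariant, so the spherical fibration of $\nu$ is trivial.

By Corollary C(ii), the $k$-truncations of $E_\nu$ and of the trivial bundle $E_{\R^N}$ are equivalent over $M$. Hence so are the diagrams $S\mapsto C_S(\nu)$ and $S\mapsto C_S(\R^N)$, indexed by sets of size at most $k$ and injections. Thus $Z_\nu\simeq Z_{\R^N}$, and Lemma \ref{GLUE LEM} gives
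\[
\Conf_k(M'\times\R^N)\cong\Conf_k(|\nu|)\simeq\Conf_k(M\times\R^N).
\]
Since $\Sigma_k$ acts freely on both sides, this is realized by an equivariant homotopy equivalence.
\end{proof}

We close with two cases of Theorem B.

\begin{example}\label{KP EX}
Let $k=2$. Then $\Aut_{\le2}(E_n)$ is the space of self-equivalences of $S^{n-1}$ commuting with the antipodal map. By Becker and Schultz \cite{BS74}, for $n$ large its homotopy groups in positive degrees are $\pi_i^s(\R P^\infty_+)$, and $e_*$ is the transfer. On the other hand, $\D_2(S^{-1})\simeq\Sigma^{-2}\R P^\infty_{-1}$, and $\R P^\infty_{-1}$ is the fibre of the transfer. Theorem B thus gives
\[
\pi_i^s(\R P^\infty_+)\cong\pi_i^s\oplus\pi_i(\R P^\infty_{-1}),\qquad i\ge1,
\]
which is the Kahn--Priddy theorem \cite{KP72}. By Theorem B(iii), the classes that extend to arity three are exactly those in the summand $\pi_i^s$, and these extend to any given arity once $n$ is large.
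\end{example}

\begin{example}
Let $k=6$, the least integer greater than $1$ that is not a prime power. For $n\ge555$, the groups $\pi_i\Aut_{\le6}(E_n)$ for $i=1,2,3$ are $\Z/2$, $\Z/2$ and $\Z/24$. The corresponding groups of $\Top(n)$ are $\Z/2$, $0$ and $\Z\oplus\Z/2$. So over $S^3$ there is a bundle of $6$-truncated $E_n$-operads which comes from no $\R^n$-bundle. Over $S^4$, the bundle of $6$-truncated operads of a vector bundle $\xi$ of rank $n$ determines, and is determined by, the class of $\xi$ in $\pi_4BO\cong\Z$ modulo $24$.
\end{example}

\end{document}
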